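# Intermingled ergodic components: nonzero Lyapunov exponents do not imply local ergodicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $C^\infty$ volume-preserving diffeomorphisms with nonzero Lyapunov exponents almost everywhere, none of whose ergodic components is open mod 0. The components are intermingled in the sense of Kan: each has positive volume in every open set. We also construct hyperbolic ergodic components that are nowhere dense. This answers the local ergodicity question raised by Burns, Dolgopyat and Pesin and by Fayad. The diffeomorphisms exist in every dimension at least five. Flows with the same properties exist on every closed manifold of dimension at least three.

## 1. Introduction

The *Pesin set* of a smooth volume-preserving diffeomorphism is the set of points at which all Lyapunov exponents are nonzero. The map is *nonuniformly hyperbolic* if this set has full volume. For a flow, the exponent along the flow is disregarded. Following Kan [K], we call disjoint sets *intermingled* if each has positive volume in every nonempty open set.

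Pesin [P] proved that the Pesin set is, mod 0, a countable union of ergodic components of positive volume. The *local ergodicity problem* asks whether these components, and hence the Pesin set, must be open mod 0 [BDP, §1.1]. Fayad [F, remark after Theorem 1.1] calls it "a challenging problem" to find hyperbolic components that are not open. He identifies the obstacle: it was not known how to remove zero exponents on a non-open set while keeping that set invariant.

### Previous results

* Local ergodicity holds under extra hypotheses on the invariant manifolds or cone fields [P, KB]. It also holds for partially hyperbolic maps whose central exponents all have the same sign [BDP].
* A transitive, nonuniformly hyperbolic, area-preserving surface diffeomorphism is ergodic [RRTU].
* Nonuniformly hyperbolic maps can have any finite or countable number of components [DHP, CHY]. In these examples the components are open mod 0.
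* A hyperbolic component can be open and dense without having full volume [F, HPT, CHPZ]. In these examples its complement carries zero exponents.
* Intermingling is known for dissipative maps [K, MW, BP], and for conservative maps with zero exponents [W].

To my knowledge, no smooth volume-preserving diffeomorphism or flow was known to have a hyperbolic ergodic component that is not open mod 0.

### New results

Throughout, $M$ is a closed connected manifold of dimension $d\ge3$ with a smooth volume $m$. Let $A=\begin{pmatrix}3&1\\2&1\end{pmatrix}$ act on $\mathbb T^2$.

**Theorem 1.** Every $C^\infty$ neighbourhood of $A\times\mathrm{id}$ on $\mathbb T^2\times M$ contains $C^\infty$ volume-preserving diffeomorphisms $f$ of each of the following kinds.

* **(a)** For any given integer $k\ge2$: $f$ is nonuniformly hyperbolic and has exactly $k$ ergodic components, and they are intermingled.
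* **(b)** $f$ is nonuniformly hyperbolic and has exactly two ergodic components. One is open and dense. The other is closed, nowhere dense and of positive volume.
* **(c)** The Pesin set is, mod 0, a closed nowhere dense set of positive volume, on which $f$ is ergodic.
* **(d)** The Pesin set and its complement are intermingled.

In every case $f$ is Bernoulli on each hyperbolic component.

**Theorem 2.** The manifold $M$ itself carries $C^\infty$ volume-preserving flows of each of the kinds (a)–(d). In (a), $k=\infty$ is also allowed. In (c), the open dense complement consists of periodic orbits. In (d), all exponents vanish almost everywhere off the Pesin set.

In (a), no component is open mod 0. The map in Theorem 1(a) is topologically mixing and almost every orbit is dense, yet it is not ergodic. So the sign condition in [BDP] cannot be dropped, and the conservative theorem of [RRTU] fails in higher dimension. Part (b) gives the configuration that Fayad asked about, in dimension five rather than on his $\mathbb T^4$. Parts (c) and (d) show that the Pesin set itself need not be open mod 0.

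Dimension three is optimal for flows. For diffeomorphisms, (a) and (b) are impossible in dimension two by [RRTU], and dimensions three and four remain open. No robustness under perturbation is claimed.

### The method

The proof has two parts, each with a parallel in [K].

The first resembles Kan's mechanism for intermingling (his Lemma 2.3). An invariant set reaches each open set through a thin bundle of orbits, of positive measure, that follows a long prescribed orbit segment. Kan's bundles consist of stable manifolds of an attractor, which requires dissipation. We instead *exchange* thin bundles of equal volume between two components (§3). The resulting map is discontinuous, but §2 shows that it is the return map of a smooth flow.

The second uses a skew product of Kan's form, in which $A$ drives the fibre motion through $\cos2\pi w_1$. Concavity of the logarithm turns a further perturbation of mean zero into a nonzero exponent (compare his Lemma 2.1). In §5 the fibre motion is along the orbits of our flow. Every invariant set of the flow is then preserved, however irregular it is. This removes Fayad's obstacle.

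Several ingredients are borrowed. The conservative form of the concavity argument is due to Shub–Wilkinson [SW] and Baraviera–Bonatti [BB], and the quadrilateral argument to Brin [Br]. The successive conjugations are in the spirit of [AK]. The idea of realizing piecewise affine maps by flows appears in [Mo].

## 2. Piecewise affine maps as return maps

Put $\ell=d-1\ge2$ and $Q=(0,1)^\ell$, with Lebesgue measure $\mu$. A *box* is a product of intervals. A *grid* on an open box is obtained by cutting each side into at most $\max(9,2^{\ell-1})$ intervals.

A *grid exchange* is given by two grids on a box and a bijection between their open cells that matches cells of equal volume. It sends each cell onto its partner by the affine map with positive diagonal linear part. Its *type* consists of the numbers of intervals and the bijection of cell indices. There are finitely many types.

**Proposition 3.** Let $1\le k\le\infty$. There are two decompositions of $Q$, mod 0, into open slabs:

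* $k$ slabs $C_i$ perpendicular to the second axis;
* slabs $S_n=\{s_{n+1}<p_1<s_n\}$, where $1=s_1>s_2>\dots\to0$.

They have the following property. Let $B$ act as a grid exchange on each $C_i$, let $T$ act as a grid exchange on each $S_n$, and put $P=B\circ T$. Then there are a $C^\infty$ divergence-free vector field $X$ on $M$ and an embedding of $Q$ as a transversal such that:

1. the flux measure on $Q$ is $\mu$;
2. if $P(p)$ is defined, the orbit of $p$ first returns to $Q$ at $P(p)$;
3. almost every point of $M$ lies on one of these orbit segments.

Note that the slabs are fixed before the exchanges are chosen.

*Proof.* Embed the solid torus $(-1,2)^\ell\times\mathbb R/20\mathbb Z$, with coordinates $(y,z)$, in $M$. On it, regard $m$ as a positive multiple of $dz\wedge dy_1\wedge\dots\wedge dy_\ell$. Divergence-free fields $Y$ correspond to closed $\ell$-forms $i_Ym$. We use forms
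$$d\psi_1\wedge\dots\wedge d\psi_\ell,\qquad \psi_j=\psi_j(y_j,z).$$
Where all $\partial\psi_j/\partial y_j$ are positive, $(\psi,z)$ are local coordinates in which $Y$ is a positive multiple of $\partial_z$. The flux through a slice $\{z=\mathrm{const}\}$ is then Lebesgue measure in $\psi$.

**Step 1: pipes and splitters.** Fix a smooth function $\sigma$ with $\sigma=0$ on $(-\infty,0]$, $\sigma=1$ on $[1,\infty)$ and $\sigma'>0$ on $(0,1)$. Write $\sigma_I$ for its affine reparametrization that rises on the interval $I$.

The *standard pipe* is the form with $\psi_j=\sigma(y_j)$. Its nonconstant orbits are labelled by $\psi\in Q$. A *pipe of flux $a$* is $a$ times a copy of this form, rescaled in $y$ to some box, with the same labels.

Suppose the $j$-th side of $Q$ is cut into intervals of lengths $a_{j,r}$. Choose disjoint closed intervals $I_{j,r}\subset[0,1]$ in the same order. The *splitter* is the form given by
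$$\psi_j(y_j,z)=(1-\sigma(z))\,\sigma(y_j)+\sigma(z)\sum_r a_{j,r}\,\sigma_{I_{j,r}}(y_j).\tag{1}$$
For $z\le0$ it is the standard pipe. For $z\ge1$ it is a sum of disjoint pipes, one of flux $\mu(C)$ for each cell $C$. For $z<1$, the map $\psi(\cdot,z)$ is a diffeomorphism of $Q$.

If $p$ lies in a cell $C$, then all $\partial\psi_j/\partial y_j$ are positive along the whole curve $\{\psi=p\}$. So the orbit labelled $p$ crosses the splitter in finite time and enters the pipe of $C$. Its new label is the image of $p$ under the affine normalization $C\to Q$.

Replacing $z$ by $1-z$ in (1) gives a *merger*, which performs the inverse operation.

**Step 2: plugs.** For each type make the following choices once and for all.

Choose centres in $(0,1)$ for the intervals $I_{j,r}$ of both grids. This assigns a point of $Q$ to each cell. Since $\ell\ge2$, the space of ordered configurations of distinct points in $Q$ is connected. So we can join the point of each cell $C$ to the point of its partner by a smooth path $c_C(z)$, $1\le z\le2$, with the paths constant near their ends and distinct at each $z$. Give all the $I_{j,r}$ a common length, so small that the closed cubes of that side centred at the $c_C(z)$ stay disjoint and inside $Q$.

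Now take a grid exchange of $Q$ of this type. On $0\le z\le1$ use the splitter of the first grid. On $1\le z\le2$ use its pipes, translated in $y$ along the paths $c_C$. On $2\le z\le3$ use the merger of the second grid. Partner cells have equal volume, so these forms fit together into a smooth closed form, the *plug*. It has three properties.

* It equals the standard pipe outside $0\le z\le3$. Orbits whose labels lie in cells cross it, and their labels change by the given exchange. These orbits cover almost all of its support.
* Its support depends only on the type. Each slice of the support is either $[0,1]^\ell$ or a finite union of disjoint closed cubes in $Q$.
* For each $r$, its $C^r$ norm is bounded uniformly over all grid exchanges. Indeed, for a fixed type the form is polynomial in the side lengths of the cells, and these lie in $[0,1]$.

**Step 3: the circuit.** Start with the standard pipe around the solid torus, and identify the section $Q\times\{0\}$ with $Q$ by its labels. Away from $z=0$, insert a splitter for the slabs $S_n$, then straight pipes of length $6$, then the corresponding merger. After this, do the same for the slabs $C_i$.

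On uncut sides use the interval $[0,1]$. For an infinite family of slabs use the intervals $[4^{-n},2\cdot4^{-n}]$.

Enumerate the straight pipes of both families as $\Pi_1,\Pi_2,\dots$. As a set, $\Pi_n$ is a closed box times an open $z$-interval. Its flux $a_n>0$ is the width of the corresponding slab, which we have not yet chosen. The sets $\Pi_n$ do not depend on the widths. If $a_n\to0$ fast enough, the series in (1) converge in $C^\infty$, and we obtain a smooth field $Y_0$ on $M$.

Define $Y_n$ from $Y_{n-1}$ by inserting into $\Pi_n$ the rescaled plug of the exchange prescribed on its slab. Do this at a fixed position, leaving a part $F_n\subset\Pi_n$ straight. Here $F_n$ is the closed cross-section of $\Pi_n$ times an open $z$-interval.

The set $K_n=\operatorname{supp}Y_n$ depends only on the first $n$ types. The set
$$V_n=M\setminus(K_n\setminus F_n)$$
is open. It is also connected. Indeed, each of its points in the solid torus can be joined within its slice to the outside of $[0,1]^\ell\times\mathbb R/20\mathbb Z$, and that outside is connected because $\ell\ge2$.

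**Step 4: filling the manifold.** We use the following fact.

> Let $V\subset M$ be open and connected, $U\subset V$ open and nonempty, $\nu$ a smooth volume and $\eta>0$. Then some diffeomorphism $\gamma$, compactly supported in $V$, satisfies $\nu(V\setminus\gamma U)<\eta$.

To prove it, take finitely many disjoint closed coordinate balls in $V$ that leave uncovered a set of measure less than $\eta$. A compactly supported diffeomorphism of $V$ moves their centres into $U$. Precomposing with radial contractions gives one that moves the whole balls into $U$. Let $\gamma$ be its inverse.

Put $G_0=\mathrm{id}$. Applying the fact to $U=\operatorname{int}F_n$, choose $G_n=G_{n-1}\circ\gamma_n$, with $\gamma_n$ compactly supported in $V_n$, such that
$$m\big(M\setminus G_n(K_n)\big)<1/n.\tag{2}$$
Make this choice depend only on the first $n$ types.

For a diffeomorphism $G$, put $G_\#Y=\frac{d(G_*m)}{dm}\,G_*Y$. This operation is linear, takes divergence-free fields to divergence-free fields, and transports oriented orbits and flux. Let $X_n=(G_n)_\#Y_n$. Then
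$$X_n-X_{n-1}=(G_{n-1})_\#\Big[\big((\gamma_n)_\#Y_n-Y_n\big)+\big(Y_n-Y_{n-1}\big)\Big].$$
On $V_n$, the field $Y_n$ is $a_n$ times a fixed field. By Step 2, $Y_n-Y_{n-1}$ is $a_n$ times a member of a $C^\infty$-bounded family. There are finitely many possibilities for $\gamma_1,\dots,\gamma_n$. Hence
$$\|X_n-X_{n-1}\|_{C^n}\le b_na_n,$$
where $b_n$ depends neither on the widths nor on the exchanges.

Now fix the widths so that $Y_0$ is smooth and $b_na_n\le2^{-n}$ for all large $n$. The first slab of each family is used to make the widths in that family sum to $1$. Then $X_n$ converges in $C^\infty$ to a divergence-free field $X$.

**Step 5: the limit.** Put $L_n=K_n\setminus\bigcup_{r>n}\Pi_r$. For $r>n$, the map $\gamma_r$ is the identity near $L_n$, and $Y_r=Y_n$ on $L_n$. Thus $G_r=G_n$ on $L_n$, and $X=X_n$ on $G_n(L_n)$. The section lies in $L_0$, which gives assertion 1.

If $P(p)$ is defined, the circuit of $p$ uses just two of the $\Pi_r$. For large $n$ it is an orbit segment of $Y_n$ that lies in $L_n$ and ends at $P(p)$. Its image under $G_n$ is an orbit segment of $X$. This gives assertion 2.

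These segments cover almost all of each $G_n(L_n)$. Since $G_n$ is the identity on $\Pi_r$ for $r>n$, (2) gives
$$m\big(M\setminus G_n(L_n)\big)\le\frac1n+\sum_{r>n}m(\Pi_r).$$
The right side tends to $0$ because the $\Pi_r$ are disjoint. This gives assertion 3. ∎

## 3. Exchanging thin bundles of orbits

On each slab $C_i$, we take $B$ to be one of two ergodic grid exchanges.

* A *baker map* cuts the first side into $2^{\ell-1}$ equal parts, and maps the resulting cells onto the cells obtained by halving all the other sides. It is isomorphic to a Bernoulli shift. Its derivative is $D=\operatorname{diag}(2^{\ell-1},\frac12,\dots,\frac12)$.
* A *rotation* is an ergodic translation of the box, viewed as a torus. Its derivative is the identity.

In both cases:

$(*)$ For almost every $p$ and every $n\ge1$, the points $B^np$ and $p$ differ in every coordinate.

We construct $T$ one slab at a time. We start with $T_0=\mathrm{id}$ and write $P_n=B\circ T_n$. Step $n$ also produces a compact set $\Lambda_n\subset Q$, possibly empty.

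At step $n$, call one of the slabs $S_r$ *fresh* if it has not yet been used and misses $\Lambda_1,\dots,\Lambda_{n-1}$. Fresh slabs exist, because the $S_r$ accumulate only on $\partial Q$. The step either does nothing, or chooses a grid exchange $T^S$ of a fresh slab $S$ and sets $P_n=P_{n-1}\circ T^S$.

Each slab is changed at most once. So the limit $P=B\circ T$ is covered by Proposition 3, and near almost every point it equals $P_n$ for all large $n$. Identities between maps below hold mod 0. At finite stages all maps are affine near almost every point, so these identities can be differentiated.

**Lemma 4.** One can choose $T$ so that $P=HBH^{-1}$, where $H$ is an invertible measure-preserving map and each $H(C_i)$ has positive measure in every nonempty open subset of $Q$. Moreover,
$$DP(Hp)=J(Bp)\,DB(p)\,J(p)^{-1}\tag{3}$$
for a measurable function $J$ with values in the positive diagonal matrices.

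*Proof.* List as $(i_n,O_n)$ all pairs consisting of an index and a member of a countable base of nonempty open sets. We construct measure-preserving involutions $h_n$, equal to the identity off $\Lambda_n$ and piecewise affine with positive diagonal derivative. With $H_n=h_n\cdots h_1$, they will satisfy
$$P_n=H_nBH_n^{-1},\qquad \eta_n:=\mu\big(H_n(C_{i_n})\cap O_n\big)>0,$$
$$\mu(\Lambda_n)\le2^{-n}\min(1,\eta_1,\dots,\eta_{n-1}).\tag{4}$$

At step $n$, write $F=P_{n-1}$, $i=i_n$ and $O=O_n$. If $H_{n-1}(C_i)$ already has positive measure in $O$, do nothing. Otherwise choose $j\ne i$ such that $H_{n-1}(C_j)$ does.

Take a fresh slab $S$. The map $H_{n-1}$ is the identity on it. Choose a typical pair $(x,x')\in(C_i\cap S)\times(C_j\cap S)$. By ergodicity, $F^{t_0}x'\in O$ for some $t_0\ge1$. By Poincaré recurrence for $F\times F$, there is $N>t_0$ with $F^Nx,F^Nx'\in S$.

These two points equal $B^Nx$ and $B^Nx'$. By $(*)$ and Fubini's theorem, any two of $x,x',F^Nx,F^Nx'$ differ in every coordinate. Also, the points $F^tx,F^tx'$ for $0\le t\le N$ are all distinct.

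Let $R$ be a small closed cube centred at $x$, and let $\tau$ be translation by $x'-x$. Put
$$R_t=F^tR,\qquad R'_t=F^t\tau R,\qquad \Lambda_n=\bigcup_{t=1}^N(R_t\cup R'_t).$$
For $R$ small enough, the following hold:

* the maps $F^t$, $0\le t\le N$, are affine on $R_0$ and on $R'_0$, and the $2N+2$ boxes are disjoint;
* $R_0\subset C_i$ and $R'_{t_0}\subset O$;
* $R_0,R'_0,R_N,R'_N$ lie in $S$ and have disjoint projections to every axis;
* the bound (4) is satisfied.

Let $\tau_t=F^t\tau F^{-t}:R_t\to R'_t$. Let $h_n$ interchange $R_t$ and $R'_t$ by $\tau_t^{\pm1}$ for $1\le t\le N$. Let $T^S$ interchange $R_t$ and $R'_t$ by $\tau_t^{\pm1}$ for $t=0$ and $t=N$ only. The four boxes moved by $T^S$ are cells of a grid on $S$ with nine intervals per side. So $T^S$ is a grid exchange.

We claim that $h_nFh_n=F\,T^S$. On $R_0$ both sides equal $F\tau_0$. On $R_N$ both equal $F\tau_N$, because $F(R'_N)$ misses $\Lambda_n$. On $R_t$ with $0<t<N$ both equal $F$. The primed boxes are symmetric, and elsewhere both sides equal $F$.

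Hence $P_n=H_nBH_n^{-1}$. Also $R'_{t_0}=h_n(R_{t_0})\subset H_n(C_i)$ mod 0, so $\eta_n>0$. This completes the step.

By (4) and the Borel–Cantelli lemma, the sequences $H_n(p)$, $DH_n(p)$ and $H_n^{-1}(p)$ are eventually constant for almost every $p$. Their limits define $H$, $J$ and $H^{-1}$, and $H$ preserves $\mu$. Passing to the limit in $P_nH_n=H_nB$ and in its derivative gives the conjugacy and (3). Finally, $H^{-1}=H_n^{-1}$ off $\bigcup_{r>n}\Lambda_r$, so
$$\mu\big(H(C_{i_n})\cap O_n\big)\ge\eta_n-\sum_{r>n}\mu(\Lambda_r)\ge\eta_n/2.\qquad∎$$

The next lemma removes bundles from a component instead of exchanging them.

**Lemma 5.** Let $k=1$ or $2$, with $B$ a baker map on each $C_i$. One can choose $T$ and sets $\Lambda_n\subset C_1$, each a finite union of closed boxes, with the following properties.

1. The set $\bigcup_n\operatorname{int}\Lambda_n$ is dense in $C_1$, and $Z=C_1\setminus\bigcup_n\Lambda_n$ has positive measure.
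2. On $Z$, the map $P$ is the first return map of $B$. Moreover $DP(p)=D^{r(p)}$, where $r$ is the return time.
3. If $k=1$, each $\Lambda_n$ is invariant, and a power of $P$ is the identity on an open subset of full measure in $\Lambda_n$.
4. If $k=2$, almost every point of $Q\setminus Z$ enters $C_2$. The first return map of $P$ to $C_2$ is $B$, with derivative $D$.

*Proof.* Let $(O_n)$ be a base of nonempty open subsets of $C_1$, and let $Z_n=C_1\setminus(\Lambda_1\cup\dots\cup\Lambda_n)$. We maintain the property that $P_n|Z_n$ is the first return map of $B$ to $Z_n$. In particular it is ergodic.

If $O_n$ meets an earlier $\Lambda_r$, it meets its interior, and we do nothing. Otherwise write $F=P_{n-1}$, take a fresh slab $S$, and choose a typical $x\in S\cap C_1$. There are $1\le t_0<N$ with $F^{t_0}x\in O_n$ and $F^Nx\in S$.

As before, take a small closed cube $R_0$ about $x$, and put $R_t=F^tR_0$ and $\Lambda_n=R_1\cup\dots\cup R_N$. We arrange that:

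* $R_0,\dots,R_N$ are disjoint boxes in $Z_{n-1}$, each an affine image of $R_0$;
* $R_{t_0}\subset O_n$ and $\mu(\Lambda_n)\le2^{-n-1}\mu(C_1)$;
* $R_0$ and $R_N$ lie in $S$ and have disjoint projections to every axis, which is possible by $(*)$.

If $k=1$, let $T^S$ interchange $R_0$ and $R_N$ by $F^{\pm N}$. Then $P_n$ permutes $R_1,\dots,R_N$ cyclically, and $P_n^N=\mathrm{id}$ on them wherever it is defined.

If $k=2$, choose also a translate $R'=\tau R_0\subset S\cap C_2$ whose projections miss those of $R_0$ and $R_N$. This is possible when $R_0$ is small. Let $T^S$ be the cycle
$$R'\xrightarrow{\ \tau^{-1}\ }R_0\xrightarrow{\ F^N\ }R_N\xrightarrow{\ \tau F^{-N}\ }R'.$$
Under $P_n$, a point $p\in R'$ passes through $R_1,\dots,R_N$ and then arrives at $F(p)=B(p)$.

In both cases $P_n=F^{N+1}$ on $R_0$, and $P_n=F$ on the rest of $Z_n$. So $P_n|Z_n$ is the first return map of $F$ to $Z_n$, and hence that of $B$.

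Later steps do not change the map on $\Lambda_n$ or on $S$. This gives assertions 3 and 4. Assertion 1 holds by construction. For almost every $p\in Z$, the return time to $Z_n$ eventually equals the return time to $Z$, which gives assertion 2. ∎

## 4. Proof of Theorem 2

Apply Proposition 3 to a map $P$ from §3, and let $\varphi_t$ be the flow of $X$. The map $(p,t)\mapsto\varphi_t(p)$ pulls $m$ back to $d\mu\,dt$. So $(M,m,\varphi)$ is, mod 0, the special flow over $P$ under the return time. In particular $X\ne0$ almost everywhere.

For a $P$-invariant set $W$, let $\widehat W$ be the union of the orbit segments over $W$. If $P|W$ is ergodic, so is the flow on $\widehat W$. Every nonempty open subset of $M$ contains a flow box $\{\varphi_t(p):p\in O,\ t\in I\}$, with $O\subset Q$ open and $I$ an open interval. Hence intermingled invariant subsets of $Q$ give intermingled subsets of $M$. Likewise, the flow saturation of an open dense subset of $Q$ is open and dense in $M$.

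The exponent along $X$ is zero almost everywhere, by recurrence. The remaining exponents, which we call *transverse*, are those of the quotient cocycle on $TM/\mathbb RX$. They exist almost everywhere by Oseledets' theorem, so they can be computed along any sequence of times tending to infinity.

Let $W$ be ergodic and of positive measure. For almost every $p\in W$, the $n$-th return time $t_n$ satisfies
$$t_n/n\to m(\widehat W)/\mu(W)\in(0,\infty).$$
At time $t_n$ the quotient cocycle is $DP^n(p)$. Over a compact subset of $Q$, the quotient norm and the Euclidean norm are comparable. It therefore suffices to find the limit of the diagonal matrices $\frac1n\log DP^n(p)$ along the returns to a compact subset of $W$ of positive measure.

* Let $W=H(C_i)$ in Lemma 4. Choose the compact set so that $(J\circ H^{-1})^{\pm1}$ is bounded on it. By (3), the limit is $\log D$ for a baker map and $0$ for a rotation.
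* Let $W=Z$ in Lemma 5. By Kac's formula, the limit is $\frac{\mu(C_1)}{\mu(Z)}\log D$.
* Let $W=Q\setminus Z$ in Lemma 5, with $k=2$. This set is ergodic by assertion 4. Choose the compact set inside $C_2$. The limit is $\frac{\mu(C_2)}{\mu(W)}\log D$.

No diagonal entry of $\log D$ is zero. On the periodic sets of Lemma 5 with $k=1$, all exponents vanish.

Lemma 4 with $k$ baker maps now gives (a). With one baker map and one rotation it gives (d).

Lemma 5 with $k=2$ gives (b). The open dense set is the saturation of $C_2\cup\bigcup_n\operatorname{int}\Lambda_n$, and its complement equals $\widehat Z$ mod 0.

Lemma 5 with $k=1$ gives (c). The open dense set is the saturation of the open sets of periodic points in assertion 3. ∎

## 5. From flows to diffeomorphisms

**Proposition 6.** Let $X$ be a smooth divergence-free field on $M$ that is nonzero almost everywhere. Let $E_1,\dots,E_k$, with $k<\infty$, be invariant sets of positive volume on which its flow is ergodic. Then arbitrarily $C^\infty$-close to $A\times\mathrm{id}$ there is a $C^\infty$ volume-preserving diffeomorphism $f$ such that:

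1. each $\mathbb T^2\times E_i$ is invariant, and every power $f^n$, $n\ge1$, is ergodic on it;
2. at almost every $(w,x)$, the exponents of $f$ include the $d-1$ transverse exponents of the flow at $x$, multiplied by a positive number;
3. almost everywhere on each $\mathbb T^2\times E_i$, the other three exponents are nonzero.

**Proof of Theorem 1.** Apply Proposition 6 to the flows of Theorem 2, taking the $E_i$ to be their hyperbolic components. The Pesin set of $f$ is then $\bigcup_i\mathbb T^2\times E_i$ mod 0, and the sets $\mathbb T^2\times E_i$ are its ergodic components. This gives (a)–(d).

By Pesin's theorem [P], a hyperbolic ergodic component splits into finitely many cyclically permuted sets, on each of which the corresponding power of $f$ is Bernoulli. By assertion 1 there is only one such set. ∎

To prove Proposition 6 we use two published facts about partially hyperbolic diffeomorphisms.

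* The strong stable and unstable bundles are uniquely integrable [HPS].
* **Burns–Wilkinson** [BW, Theorem 5.1]. Let $f$ be $C^2$, partially hyperbolic and center bunched. Suppose a measurable set agrees mod 0 with a union of strong stable leaves, and also with a union of strong unstable leaves. Then its set of Lebesgue density points is a union of accessibility classes.

An accessibility class consists of the points that can be joined to a given point by finitely many arcs in strong stable and unstable leaves. Every diffeomorphism $C^1$-close to $A\times\mathrm{id}$ is partially hyperbolic and center bunched, with one-dimensional strong bundles.

*Proof of Proposition 6.*

**Step 1: the map.** Multiply $X$ by a small positive constant, so that its flow $\varphi_t$ is as $C^\infty$-close to the identity as we wish for $|t|\le2$.

Let $e_u,e_s$ be unit eigenvectors of $A$, with eigenvalues $\lambda=2+\sqrt3$ and $\lambda^{-1}$. Write $\partial_u,\partial_s$ for the derivatives along them. We regard $e_u,e_s,X$ as commuting fields on $\mathbb T^2\times M$. For small $\delta\ge0$, define the Kan-type skew product
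$$F_\delta(w,x)=\big(Aw,\ \varphi_{a(w)}x\big),\qquad a(w)=1+\delta\cos2\pi w_1 .$$

Let $h(w,x)=g(w)b(x)$, where the smooth functions $g,b$ will be chosen below. The field $(Xh)e_u-(\partial_uh)X$ is divergence-free. Let $\Psi_\varepsilon$ be its flow, and put
$$f=F_\delta\circ\Psi_\varepsilon .$$
This map preserves volume, and it is close to $A\times\mathrm{id}$ when $\varepsilon,\delta$ are small.

We have $\Psi_\varepsilon(w,x)=(w+Ue_u,\ \varphi_Vx)$, where
$$U=\int_0^\varepsilon(Xh)\circ\Psi_t\,dt,\qquad V=-\int_0^\varepsilon(\partial_uh)\circ\Psi_t\,dt .$$
Thus $f$ moves $x$ along its orbit for the time $\theta=V+a\circ\Psi_\varepsilon\ge\frac12$. In particular, each $\mathbb T^2\times E_i$ is invariant.

The bundle $\operatorname{span}(e_s,e_u,X)$ is $Df$-invariant, and the quotient by it is $TM/\mathbb RX$. On this quotient, $Df^n$ acts as $D\varphi_t$ with $t=\sum_{j<n}\theta\circ f^j$. Birkhoff's theorem now gives assertion 2. Here and below we use the standard fact that the Lyapunov spectrum is the union of the spectra on the successive quotients of a measurable invariant flag.

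**Step 2: the strong bundles.** In the frame $(e_u,X)$, the map $D\Psi_\varepsilon$ acts by
$$\mathsf N=\begin{pmatrix}n_{11}&n_{12}\\ n_{21}&n_{22}\end{pmatrix}=\begin{pmatrix}1+\partial_uU&XU\\ \partial_uV&1+XV\end{pmatrix}.$$
This identity remains valid where $X$ vanishes. Differentiating in $\varepsilon$ gives
$$\frac{d\mathsf N}{d\varepsilon}=(\mathsf L\circ\Psi_\varepsilon)\,\mathsf N,\qquad \mathsf L=\begin{pmatrix}\partial_uXh&X^2h\\-\partial_u^2h&-\partial_uXh\end{pmatrix}.$$
Hence $\det\mathsf N=1$ and $\mathsf N=I+\varepsilon\mathsf L+O(\varepsilon^2)$ uniformly. In the same frame, $Df$ acts by
$$\mathsf A=\begin{pmatrix}\lambda&0\\ \alpha&1\end{pmatrix}\mathsf N,\qquad\alpha=(\partial_ua)\circ\Psi_\varepsilon .$$

The field $v^u=e_u+\kappa X$ spans an invariant line provided that
$$\kappa\circ f=\lambda^{-1}\Big(\alpha+\frac{n_{21}+n_{22}\kappa}{n_{11}+n_{12}\kappa}\Big).\tag{5}$$
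For small $\varepsilon,\delta$, this is the fixed point equation of a uniform contraction on the unit ball of $C^0(\mathbb T^2\times M)$. Its solution $\kappa$ depends continuously on $(\varepsilon,\delta)$. The derivative $Df$ multiplies $v^u$ by $\lambda(n_{11}+n_{12}\kappa)$, which is close to $\lambda$. So $v^u$ spans the strong unstable bundle.

Similarly, $Df\,e_s=\lambda^{-1}e_s+\beta_1e_u+\beta_2X$ for a smooth pair $\beta=(\beta_1,\beta_2)$. Since $\|\mathsf A^{-1}\|<\lambda$, the equation
$$\Xi=\mathsf A^{-1}\big(\lambda^{-1}\,\Xi\circ f-\beta\big)\tag{6}$$
has a unique continuous solution $\Xi=(\xi,\zeta)$. The derivative $Df$ multiplies $v^s=e_s+\xi e_u+\zeta X$ by $\lambda^{-1}$. So $v^s$ spans the strong stable bundle.

**Step 3: concavity and the choice of parameters.** Define $r_s,r_u\ne0$ by $r_se_s+r_ue_u=(1,0)$. In $\mathbb T^2$, let
$$\Gamma_s=\{te_s:|t|\le|r_s|\},\qquad\Gamma_u=\{te_u:|t|\le|r_u|\}.$$
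We shall choose $g$ vanishing near $\Gamma_s\cup\Gamma_u$, together with $b$ and small $\varepsilon,\delta>0$, so that
$$c_i:=-\frac1{m(E_i)}\int_{\mathbb T^2\times E_i}\log(n_{11}+n_{12}\kappa)>0\qquad(1\le i\le k).\tag{7}$$

First let $\delta=0$. Equation (5) gives $\kappa=O(\varepsilon)$, and then
$$\kappa\circ f=\lambda^{-1}(\kappa-\varepsilon\,\partial_u^2h)+O(\varepsilon^2).$$
Therefore, uniformly as $\varepsilon\to0$,
$$\kappa/\varepsilon\longrightarrow-\sum_{j\ge1}\lambda^{-j}(\partial_u^2h)\circ F_0^{-j}.$$
We also have
$$\log(n_{11}+n_{12}\kappa)=\partial_uU-\tfrac12(\partial_uU)^2+n_{12}\kappa+O(\varepsilon^3).$$
The term $\partial_uU$ has integral zero on every torus $\mathbb T^2\times\{x\}$. It follows that
$$\lim_{\varepsilon\to0}\frac{m(E_i)\,c_i}{\varepsilon^2}=\frac12\|\partial_ug\|_2^2\int_{E_i}(Xb)^2+\sum_{j\ge1}\lambda^{-j}I_j\int_{E_i}(X^2b)\,(b\circ\varphi_{-j}),\tag{8}$$
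where $I_j=\int_{\mathbb T^2}g\cdot\big((\partial_u^2g)\circ A^{-j}\big)$.

For each $i$, the functions $b$ with $Xb=0$ almost everywhere on $E_i$ form a proper subspace of $C^\infty(M)$. Choose $b$ outside these finitely many subspaces.

Choose a nonperiodic point $w_*\notin\Gamma_s\cup\Gamma_u$. Let $g(w)=g_0((w-w_*)/\rho)$, where $g_0$ is a fixed nonzero bump function. By scaling, both $\|\partial_ug\|_2>0$ and $\|g\|_2\|\partial_u^2g\|_2$ are independent of small $\rho$. So the $I_j$ are bounded uniformly in $j$ and $\rho$.

For each fixed $j$, we have $I_j=0$ when $\rho$ is small, because $A^jw_*\ne w_*$. Hence the series in (8) tends to $0$ as $\rho\to0$, while the first term is a positive constant.

Fix $\rho$ so small that (8) is positive for every $i$ and $g$ vanishes near $\Gamma_s\cup\Gamma_u$. Then fix a small $\varepsilon>0$ for which (7) holds at $\delta=0$. By continuity, (7) still holds for small $\delta>0$. Fix such a $\delta$.

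**Step 4: the accessibility classes are the sets $\mathbb T^2\times(\text{orbit of }\varphi)$.** By unique integrability, $v^s$ and $v^u$ generate continuous flows. These move $x$ along its $\varphi$-orbit, for the times $\int\zeta$ and $\int\kappa$ respectively. So each class lies in a set of the stated form.

Following $v^s$ and then $v^u$ joins any point to the fibre $\{0\}\times M$. It remains to join $(0,x)$ to $(0,\varphi_tx)$ for every $t$.

For $0\le r\le1$, start at $(0,x)$ and follow four legs:

1. $v^s$ for time $rr_s$;
2. $v^u$ for time $rr_u$;
3. $v^s$ for time $-rr_s$;
4. $v^u$ until the lift of $w$ to $\mathbb R^2$ returns to $0$.

The last leg is well defined, because the $e_s$-coordinate of the lift is zero after three legs. The endpoint is $(0,\varphi_{t(r)}x)$, where $t(r)$ is the sum of the four integrals of $\zeta$ and $\kappa$. The function $t(r)$ is continuous, and $t(0)=0$.

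We compute $t(1)$. We have $A\Gamma_s\subset\Gamma_s$ and $A^{-1}\Gamma_u\subset\Gamma_u$, and $\Psi_\varepsilon$ is the identity near $(\Gamma_s\cup\Gamma_u)\times M$. So (5) and (6) give
$$\xi=0,\qquad\zeta=-\sum_{j\ge0}\lambda^{-j}(\partial_sa)\circ A^j\qquad\text{on }\Gamma_s\times M,$$
$$\kappa=\sum_{j\ge1}\lambda^{-j}(\partial_ua)\circ A^{-j}\qquad\text{on }\Gamma_u\times M.$$

Let $w_0=r_se_s$, which equals $-r_ue_u$ in $\mathbb T^2$. For $r=1$, the first leg runs over $\Gamma_s$ from $0$ to $w_0$, and the second runs over $\Gamma_u$ from $w_0$ to $0$. Together they contribute
$$\sum_{j\in\mathbb Z}\big(a(0)-a(A^jw_0)\big).$$
The last two legs contribute the same sum with $-w_0$ in place of $w_0$. Since $a$ is even,
$$t(1)=2\delta\sum_{j\in\mathbb Z}\big(1-\cos2\pi(A^jw_0)_1\big).$$
This number does not depend on $x$. It is positive, because the first coordinate of $A^jw_0=\lambda^{-j}r_se_s$ is small and nonzero for large $j$.

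By the intermediate value theorem, $(0,x)$ is joined to $(0,\varphi_tx)$ for every $x$ and every $t\in[0,t(1)]$. Concatenating and reversing these paths gives all $t\in\mathbb R$.

**Step 5: ergodicity.** Fix $n\ge1$ and a continuous function $\phi$. Let $\phi^+$ and $\phi^-$ be the upper limits of its forward and backward Birkhoff averages under $f^n$. Then $\phi^+$ is constant on strong stable leaves, $\phi^-$ is constant on strong unstable leaves, and $\phi^+=\phi^-$ almost everywhere.

By the Burns–Wilkinson theorem and Step 4, each set $\{\phi^+\le c\}$ equals, mod 0, the product of $\mathbb T^2$ with a $\varphi$-invariant set. Hence $\phi^+$ is almost everywhere constant on $\mathbb T^2\times E_i$. Continuous functions are dense in $L^1$, so $f^n$ is ergodic there. This proves assertion 1.

**Step 6: the three remaining exponents.** Over $\mathbb T^2\times E_i$, consider the invariant flag
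$$\mathbb Rv^u\subset\operatorname{span}(e_u,X)\subset\operatorname{span}(e_s,e_u,X).$$
Its successive quotients are generated by $v^u$, $X$ and $e_s$. Since $\det\mathsf A=\lambda$, the derivative $Df$ multiplies these generators by
$$\lambda(n_{11}+n_{12}\kappa),\qquad(n_{11}+n_{12}\kappa)^{-1},\qquad\lambda^{-1}.$$
Along returns to a set on which $|X|$ is bounded below, the generators have quotient norms bounded above and below. By Step 5 and Birkhoff's theorem, the three exponents are therefore
$$\log\lambda-c_i,\qquad c_i,\qquad-\log\lambda .$$
The first is positive because $v^u$ is uniformly expanded. The second is positive by (7), and the third is negative. This proves assertion 3. ∎
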